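\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cR}{\check R}
\newcommand{\bS}{\mathbf S}
\newcommand{\bY}{\mathbf Y}
\newcommand{\Var}{\mathsf V}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\cl}{\mathrm{cl}}

\begin{document}

\title{Scaling limit and universality of spin transport for the isotropic Heisenberg quantum chains at infinite temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use the fusion relations of the rational $R$-matrices to prove that spin transport in the Heisenberg chain at infinite temperature has a scaling limit. The variance of the spin transferred between the points $(0,0)$ and $(x,t)$, divided by $t^{2/3}$, converges to a non-trivial function of $x/t^{2/3}$, at a power-law rate. With explicit scale factors, this function is the same for the integrable chains of every spin, for their integrable Trotterizations and for a classical lattice Landau--Lifshitz magnet.
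\end{abstract}

\section{Introduction}

Spin transport is one of the main reasons for studying exactly solvable chains out of equilibrium. It was a motivation of Faldella, Kitanine and Niccoli \cite{FKN}, who described the spectrum of the inhomogeneous XXZ chain with arbitrary boundary fields by a system of quadratic equations. They left the homogeneous and thermodynamic limits open. For transport at high temperature there is a further obstacle: exponentially many eigenstates contribute to a dynamical correlation function.

The isotropic point is of particular interest. Numerical work \cite{Zni,LZP17} showed that magnetization spreads there over a distance $t^{2/3}$. It was then observed \cite{LZP19} that the spin correlation function collapses onto a single curve, very close to the stationary Kardar--Parisi--Zhang (KPZ) function of Pr\"ahofer and Spohn \cite{PS}. Similar behavior was found for other integrable isotropic chains \cite{DM}, for classical magnets \cite{Das,KP} and in experiments \cite{Sch,Wei,Ros}. The higher cumulants differ from those of KPZ \cite{Ros,Tak}. These observations suggest that a scaling function exists, that it is independent of the model, and that it is a classical object.

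A physical explanation comes from generalized hydrodynamics. The exponent was derived there by a self-consistency argument for large bound states \cite{GV}. These states were identified with classical solitons in \cite{DGIV}, and the universality of the exponent was argued in \cite{IDGVW}; see the review \cite{BGI} and the recent work \cite{KUD}. On the mathematical side, there are lower bounds on the diffusion constant \cite{Pro,MKP}. Their divergence at the isotropic point was obtained with hydrodynamic input in \cite{IDMP}, and bounds on superdiffusive exponents were obtained under clustering assumptions in \cite{Doy}. We know of no published proof of a scaling limit.

In this paper we prove the three statements above. Let $\Var(x,t)$ be the variance of the spin transferred between $(0,0)$ and $(x,t)$, and let $\chi$ be the variance of one spin component. We show that there are $c>0$ and a function $g$, with $g(0)>0$, such that
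\begin{equation}\label{intro}
\Var(x,t)=(\chi t)^{2/3}\,g\Big(\frac{\chi x}{(\chi t)^{2/3}}\Big)+O(t^{2/3-c}).
\end{equation}
The same $g$ appears for the spin-1/2 Heisenberg chain, for the integrable chains of higher spin, for the corresponding quantum circuits and for the classical circuit of Krajnik and Prosen. The spin correlation function is half the second difference of $\Var$ in $x$, so it has a scaling limit too. The exponent $2/3$ is an intermediate step of the proof.

The proof has two parts. First, we replace the time evolution by a small power of $t$ steps performed with auxiliary spaces of very large spin. For this we use the fusion relations, whose first member is the quantum determinant condition behind the equations of \cite{FKN}. We apply them to observables instead of eigenstates. The use of higher auxiliary spins goes back to the quasi-local charges of \cite{IMP,IQDB}, and the resulting linear equation is a rigorous counterpart of the dressing equation used in \cite{IDMP,GV}. Second, we show that the dynamics of large spins stays classical for a number of steps which is a \emph{power} of the spin. This follows from the polynomial growth of degrees under integrable maps, a phenomenon known as vanishing algebraic entropy \cite{BV}. A single classical system then approximates the quantum chain at all times between $t$ and $t^2$, which forces convergence.

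The paper is organized as follows. In Section 2 we introduce the models and their $R$-matrices. Section 3 gives a spectral representation of the transferred spin. In Section 4 we derive and solve the linear equation, and in Section 5 we treat the classical limit. The main result is stated and proved in Section 6. Open problems are discussed in the conclusion, and the appendix contains a spectral gap estimate.

\section{Rational $R$-matrices and isotropic spin chains}

Let $\bS$ be the spin-$s$ operators on $\mathbb C^d$, $d=2s+1$, and let $P_J$ be the projector onto total spin $J$ in $\mathbb C^d\otimes\mathbb C^{d'}$. The rational $R$-matrix \cite{KRS} is
\begin{equation}\label{R}
R(v)=\sum_J\rho_J(v)P_J,\qquad \rho_{J-1}(v)=\frac{v-iJ}{v+iJ}\,\rho_J(v),\qquad \rho_{s+s'}=1 .
\end{equation}
We write $\cR$ for $R$ followed by the flip of the two factors. These matrices satisfy the Yang--Baxter equation, $R(v)R(-v)=1$ and $R(v)^\dagger=R(\bar v)^{-1}$. The poles of $R^{\pm1}$ are imaginary and of modulus at least $1$. For $d=d'$ we have $\cR(0)=1$. For $d'=2$, $R(v)$ is proportional to $v+i/2+i\,\bS\cdot\boldsymbol\sigma$.

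We consider three families of models on $\mathbb Z$.
\begin{itemize}
\item[(H)] The spin-$s$ chain \cite{Takh,Bab} with Hamiltonian
\[
H=\sum_x\mathsf h_{x,x+1},\qquad \mathsf h=\sum_J\Big(1+\frac12+\dots+\frac1J\Big)P_J .
\]
For $s=1/2$ this is the Heisenberg chain, $\mathsf h=\bS_x\cdot\bS_{x+1}+3/4$. Up to a phase, $\cR(v)=\exp(-2iv\mathsf h+O(v^2))$.
\item[(F)] The spin-$s$ circuit \cite{VZP} with gate $\cR(\tau)$, for fixed $\tau>0$. In one period the gate acts on all bonds $(2j-1,2j)$ and then on all bonds $(2j,2j+1)$. After $n$ periods the time is $t=2\tau n$.
\item[(C)] The classical circuit \cite{KP} with the same geometry and $t=2\tau n$. The spins are unit vectors, and the gate $r:(\xi_1,\xi_2)\mapsto(\xi_1',\xi_2')$ is
\[
\xi_1'=\frac{|\Sigma|^2\xi_1+\tau^2\xi_2-2\tau\,\xi_1\times\xi_2}{|\Sigma|^2+\tau^2},\qquad
\xi_1'+\xi_2'=\xi_1+\xi_2=\Sigma .
\]
It is a rotation about $\Sigma$ by an angle depending on $|\Sigma|$, so it preserves the uniform measure.
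\end{itemize}
The infinite temperature average $\langle\cdot\rangle$ is the normalized trace, or the uniform product measure in case (C). We put $\chi=s(s+1)/3$ for (H) and (F), and $\chi=1/3$ for (C). The quantity we study is
\begin{equation}\label{defV}
\Var(x,t)=\Big\langle\Big(\sum_{y\le x}S^z_y(t)-\sum_{y\le0}S^z_y(0)\Big)^2\Big\rangle .
\end{equation}
The difference of the sums is defined through the continuity equation. For the circuits $x$ is even. For (H), the Lieb--Robinson bound shows that $\Var$ is also the thermodynamic limit taken in the middle of an open chain with arbitrary boundary fields. Translation invariance gives, for (H),
\begin{equation}\label{second}
2\langle S^z_x(t)S^z_0\rangle=\Var(x+1,t)+\Var(x-1,t)-2\Var(x,t).
\end{equation}
We write $A\lesssim B$ for $|A|\le CB$, and $A\asymp B$ for a two-sided bound.

\subsection{Words and their first properties}

A \emph{line} is a pair $(d,z)$ of a dimension $d\ge2$ and a rapidity $z\in\mathbb C$. Lines with $d=1$ are omitted whenever they occur. A \emph{word} $V$ is a finite sequence of lines. The same letter denotes the tensor product of their spaces, and $S_V$ is the $z$-component of their total spin.

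The exchange of two neighboring lines is represented by $\cR(z-z')$, which is invertible if $|\operatorname{Im}(z-z')|<1$. By the relations above, every permutation of lines is then represented by a well defined operator, and the exchange of two identical lines acts as the identity. We denote by $\cR_{VW}:V\otimes W\to W\otimes V$ the exchange of two words.

A \emph{block} is either a real line $(d,u)$, $u\in\mathbb R$, or a \emph{pair}
\[
\big((d,z),(d,\bar z)\big),\qquad z=u+iy,\quad |y|<1/2 .
\]
Pairs play the role of a complementary series. A word made of blocks is called \emph{unitary}.

\begin{lemma}\label{unitary}
Every block has an $SU(2)$-invariant scalar product such that the exchange of any two blocks is unitary.
\end{lemma}
\begin{proof}
We take the metric $\Gamma=1$ for a real line and $\Gamma=\cR(z-\bar z)$ for a pair. The eigenvalues of the latter on the spins $J-1$ and $J$ have ratio $(J-2y)/(J+2y)$, so $\Gamma>0$. Let $\bar V$ be the word with conjugate rapidities. Then $\cR_{VW}^\dagger=\cR_{\bar V\bar W}^{-1}$. Since $\Gamma_V:V\to\bar V$ is a permutation of lines, $(\Gamma_W\otimes\Gamma_V)\cR_{VW}=\cR_{\bar V\bar W}(\Gamma_V\otimes\Gamma_W)$. Hence $\cR_{VW}$ preserves the metrics.
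\end{proof}

From now on adjoints $X^*$ refer to these scalar products, and $\|X\|^2=\langle X^*X\rangle$. At the endpoint $y=1/2$ we use the standard fusion relation.

\begin{lemma}[\cite{KR,CP}]\label{fusion}
Let $V=((d,u+i/2),(d,u-i/2))$. In a suitable basis of $V$, the operator $S_V$ and the $R$-matrices of $V$ with all real lines are block triangular, with two diagonal blocks. On the first block, of dimension one, $S_V=0$ and the $R$-matrices are scalar. On the second block they are the operators of the word $((d+1,u),(d-1,u))$, up to scalar factors in the $R$-matrices.
\end{lemma}

\section{Spectral representation of the transferred spin}

\subsection{Height function}

For two words we define
\begin{equation}\label{psi}
\psi(V,W)=\big\langle\big(S_V-\cR_{VW}^{-1}S_W\cR_{VW}\big)^2\big\rangle .
\end{equation}
This is a rational function of the rapidities, symmetric in the lines of each word. Let $\mathbb G$ be the free abelian group generated by the blocks. We write $[d,u]\in\mathbb G$ for a real line, and $e=[2,0]$.

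\begin{proposition}
For unitary words, $\psi(V,W)=\psi(\alpha)$ depends only on $\alpha=V-W\in\mathbb G$. There are an orthogonal representation $U$ of $\mathbb G$ on a real Hilbert space and a map $b$ into this space such that
\[
b(\alpha+\alpha')=b(\alpha)+U_\alpha b(\alpha'),\qquad \psi(\alpha)=\|b(\alpha)\|^2 .
\]
\end{proposition}
\begin{proof}
Fix a unitary word. For a subset $I$ of its blocks let $B$ be a permutation bringing $I$ to the front, and put $h(I)=B^{-1}S_IB$. Exchanges conserve the spin, so $h(I)$ does not depend on the choice of $B$. It depends only on the class of $I$ in $\mathbb G$, since identical blocks are exchanged trivially.

A reordering of the word conjugates all the $h(I)$ by one unitary operator. In the order $(I\cap I',I\setminus I',I'\setminus I,\dots)$ we see that
\[
\|h(I)-h(I')\|^2=\psi(I\setminus I',I'\setminus I).
\]
This gives the first claim. Any finite subset of $\mathbb G$ can be translated to a family of subsets of one word, so $\psi$ is conditionally of negative type. The pair $(U,b)$ is given by the GNS construction \cite[Appendix C]{BHV}.
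\end{proof}

The sums in \eqref{defV} are heights of this kind. In the circuit (F), give the rapidities $\tau$ and $0$ to the odd and even sites. Each gate then exchanges two lines. In one period, the set of lines to the left of an even cut loses a line $(d,\tau)$ and gains a line $(d,0)$. Therefore
\begin{equation}\label{circuit}
\Var(x,2\tau n)=\psi\big((n+\tfrac x2)[d,0]-(n-\tfrac x2)[d,\tau]\big).
\end{equation}

For a block $V$ let $\Phi_V(X)$ be the normalized partial trace over $e$ of $\cR_{eV}^{-1}X\cR_{eV}$. It is a contraction for $\|\cdot\|$. Computing heights in the order $(e,\dots,e,V,W)$ we obtain
\begin{equation}\label{corr}
\big(b(V),U_e^x\,b(W)\big)=\big\langle\Phi_V^x(S_V)\;\cR_{VW}^{-1}S_W\cR_{VW}\big\rangle,\qquad x\ge0 .
\end{equation}
For a real line, the explicit form of the $R$-matrix gives
\begin{equation}\label{rline}
\Phi_V(S_V)=r_d(u)S_V,\qquad r_d(u)=1-\frac1{u^2+d^2/4}.
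\end{equation}
For pairs we need the following estimate, proved in the appendix. It is uniform in $y$. Throughout the paper,
\[
\ell=(d^2+u^2)^2/d^2,\qquad \delta=1/2-|y| .
\]

\begin{lemma}\label{gap}
There is $c_0>0$ such that, for every pair $V$ and every $z$-component $X$ of a vector operator on $V$,
\[
\operatorname{Re}\langle X^*(1-\Phi_V)X\rangle\ge c_0\,\ell^{-1}\|X\|^2 .
\]
\end{lemma}

\subsection{Spectral measure}

Each $\alpha\in\mathbb G$ defines a unimodular function $a_\alpha$ on the compact dual group of $\mathbb G$. We write $a_d(u)$ for the function of a real line, with $a_1=1$, and $c_d(z)$ for that of a pair. We put $a_e=e^{ik}$, with $|k|\le\pi$.

\begin{proposition}
There is a $\sigma$-finite measure $\nu$ on the dual group such that
\begin{equation}\label{spec}
\big(b(\alpha),b(\alpha')\big)=\int(\bar a_\alpha-1)(a_{\alpha'}-1)\dd\nu .
\end{equation}
Under $\nu_0=|e^{ik}-1|^2\nu$, the variable $k$ has the distribution $\mathrm dk/8\pi$. The functions $a_d(u)-1$ and $c_d(z)-1$ are smooth in their parameters with values in $L^2(\nu)$. Moreover $c_d(u)=a_d(u)^2$ for real $u$, and
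\begin{equation}\label{harm}
c_d\;\partial\bar\partial c_d=\partial c_d\;\bar\partial c_d\qquad\nu\text{-almost everywhere},
\end{equation}
where $\partial=\partial/\partial z$.
\end{proposition}
\begin{proof}
Let $\nu_0$ be the spectral measure of $b(e)$. The distribution of $k$ follows from $\psi(xe)=|x|/4$. By \eqref{corr}, \eqref{rline} and Lemma \ref{gap}, the Ces\`aro means of $(b(V),U_e^xb(V))$ tend to zero for each block $V$. So $b(V)$ is orthogonal to the $U_e$-invariant vectors, and by the cocycle identity so is every $b(\alpha)$. Formula \eqref{spec} now follows from $(U_e-1)b(\alpha)=(U_\alpha-1)b(e)$.

The Gram kernels of $a_d(u)-1$ and $c_d(z)-1$ are smooth by \eqref{psi}, which implies smoothness in $L^2(\nu)$. A pair with $y=0$ consists of two copies of a real line, so $c_d(u)=a_d(u)^2$.

For $\alpha\in\mathbb G$, the integral $\int a_\alpha\,c_d(z)c_d(z')\dd\nu_0$ is a linear combination of values of $\psi$. It is therefore of the form $\Psi(z,\bar z,z',\bar z')$, where $\Psi(z,w,z',w')$ is a symmetric rational function, regular at these points. At $z'=z$, $w'=w$ the symmetry gives $\partial_z\partial_w\Psi=\partial_z\partial_{w'}\Psi$. Thus the two sides of \eqref{harm} have the same Fourier coefficients with respect to $\nu_0$.
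\end{proof}

We define real functions $\omega_d$ by $a_d'(0)=i\omega_da_d(0)$, and put $\omega=\omega_2$. Since $\omega_d^2=-\operatorname{Re}\big(\bar a_d(0)a_d''(0)\big)$, we have $\omega_d\in L^2(\nu)\cap L^4(\nu)$. Taylor's formula then gives
\begin{equation}\label{trotter}
\big\|\big(a_d(t/n)/a_d(0)\big)^n-e^{it\omega_d}\big\|_\nu\le C_d\,t^2/n,\qquad n\ge|t| .
\end{equation}
Take $\tau=t/2n$ in \eqref{circuit}, with one more line if $x$ is odd, and let $n\to\infty$. By the Trotter formula we obtain, for the model (H),
\begin{equation}\label{ham}
\Var(x,t)=\big\|a_d(0)^xe^{-it\omega_d/2}-1\big\|_\nu^2 .
\end{equation}
All the quantum models are thus described by the single measure $\nu$.

\subsection{Sum rules}

To select small momenta we use, for an integer $M\ge1$, the measure
\[
\mu=\sum_{|x|<M}\Big(1-\frac{|x|}M\Big)e^{ikx}\;\nu .
\]
Its density is the Fej\'er kernel, which lies in $[0,M]$ and is of order $M$ for $|k|\le1/M$. We have $\|k\|_\mu\lesssim1$ and $\nu(|k|>1/M)\lesssim M$. Hence, for every unimodular function $\vartheta$,
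\begin{equation}\label{munu}
\|\vartheta-1\|_\nu^2\lesssim M+M^{-1}\|\vartheta-1\|_\mu^2 .
\end{equation}

Let $N$ be a large parameter, with $M\le N$. We write $A\prec B$ if $|A|\le C_\epsilon N^\epsilon B$ for every $\epsilon>0$. This relation does not change if $N$ is replaced by a fixed power of $N$, and we do so freely.

\begin{proposition}\label{sumrules}
For $d\le N$, $u\in\mathbb R$ and $\delta\ge1/N$,
\[
\|a_d(u)-1\|_\mu^2\lesssim d^2(d^2+u^2),\quad
\|a_{d+1}(u)-a_{d-1}(u)\|_\mu^2\prec\ell,\quad
\|\partial c_d(z)\|_\mu^2\prec\ell\,\delta^{-2}.
\]
In particular $\|\omega_d\|_\mu\prec1$ for fixed $d$.
\end{proposition}
\begin{proof}
For each of the three functions $F$ put $\gamma_x=\int e^{ikx}|F|^2\dd\nu$. Then $|\gamma_x|\le\gamma_0$ and $\|F\|^2_\mu=\sum_{|x|<M}(1-|x|/M)\gamma_x$. In the first case $\gamma_x=r_d(u)^{|x|}(d^2-1)/12$, which gives the bound.

In the second case, \eqref{corr} and \eqref{rline} give $\gamma_x\lesssim d^2\exp(-|x|/(d^2+u^2))$. The matrix $R(0)$ changes the sign of the matrix elements between the spins $J$ and $J\pm1$. The operator squared in \eqref{psi} is therefore the $J$-diagonal part of $S_V-S_W$, which is $d\,(S_V+S_W)/(J(J+1))$. So
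\[
\gamma_0=\frac{d^2}{3(d^2-1)}\sum_{J=1}^{d-1}\frac{2J+1}{J(J+1)}\lesssim\log d .
\]
The two estimates together give the second bound.

In the third case let $V=((d,z),(d,w))$ and $W=((d,z'),(d,w'))$. Then $\gamma_0$ is the value at $w=\bar z$ of the rational function
\[
\kappa(z,w)=-\tfrac12\,\partial_z\partial_{w'}\psi(V,W)\big|_{z'=z,\,w'=w}.
\]
We compute $\kappa$ for real arguments. Put $D(v)=\cR(v)^{-1}S^z_1\cR(v)-S^z_1$, and let $I=\{w,w'\}$. In the order $(w,w',z,z')$, the operator $h(V)-h(I)$ is $D(w'-z)$ acting on the two middle factors. In the order $(w',w,z',z)$, the operator $h(W)-h(I)$ is $D(w-z')$ on the same factors. The two orders differ by $\cR_{12}(w-w')\cR_{34}(z-z')$.

With $\epsilon=z-z'$ and $\epsilon'=w'-w$ we get, up to terms of third order,
\[
\psi(V,W)=\big\|(\epsilon'-\epsilon)D'_{23}+\epsilon'[A_{12},D_{23}]+\epsilon[\tilde A_{34},D_{23}]\big\|^2,
\]
where $A$ and $\tilde A$ are $SU(2)$-invariant. Their partial traces are scalar, so the three terms are orthogonal and $\kappa=\|D'(w-z)\|^2$. With the matrix elements \eqref{T} of the appendix this becomes
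\[
\kappa(z,w)=\frac2{3d^2}\sum_{J=1}^{d-1}\frac{J^3(d^2-J^2)}{(J^2+(z-w)^2)^2}.
\]
At $z-w=2iy$ we find $\gamma_0\lesssim\delta^{-2}+\log d$. This is enough if $\ell\ge M$.

Suppose $\ell<M$. Let $p(\zeta)=\sum_{0\le x<M}(1-x/M)\zeta^x$ and $\theta(\zeta)=(1+\zeta)/2$. We have to bound $\sum p_x\gamma_x$, and we split $p=p\,(1-\theta^n)+p\,\theta^n$. The absolute values of the coefficients of $(1-\zeta)p$ sum to $2$, so those of $p\,(1-\theta^n)$ sum to at most $n$. This part contributes at most $n\gamma_0$.

By \eqref{corr}, the second part contributes a mixed derivative of
\[
\big\langle(p\,\theta^n)(\Phi_V)(S_V)\;\cR_{VW}^{-1}S_W\cR_{VW}\big\rangle ,
\]
with one derivative in $V$ and one in $W$. The metrics, the $R$-matrices, their inverses and their derivatives are bounded here by $(d/\delta)^C$. By Lemma \ref{gap}, $\theta(\Phi_V)$ has norm at most $1-c_0/4\ell$ on vector operators. The second part is thus at most $nN^C(1-c_0/4\ell)^{n-1}$. We conclude by taking $n$ equal to a large multiple of $\ell\log N$.
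\end{proof}

\section{Fusion relations and reduction to large spins}

Put $q_d=(d^2-1)/3$. The results of this section are collected in the following theorem. Its second part says that every line acts, to leading order, as a translation combined with the Heisenberg evolution.

\begin{theorem}\label{reduction}
Let $1\le t\le N$, $2\le d\le N$, $1\le|n|\le N$ and $|u|\lesssim d$.
\begin{itemize}
\item[I)] We have $\|e^{it\omega}-1\|_\mu^2\prec t^{4/3}$ and $\|e^{it\omega}-1\|_\nu^2=t^{2/3+o(1)}$.
\item[II)] We have $\big\|a_d(u)^n-e^{inq_d(k+u\omega)}\big\|_\nu^2\prec d^2|n|^{1/2}$.
\item[III)] For fixed $d$, we have $\|e^{it\omega_d}-e^{itq_d\omega}\|_\nu^2\prec t^{1/2}$.
\end{itemize}
\end{theorem}

The proof occupies the next three subsections.

\subsection{The linear equation}

A \emph{test function} is $\vartheta=a_\alpha$, where $\alpha$ is a signed sum of at most $N$ real lines of dimension at most $N$. We define
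\[
\beta_d(u)=\frac1{d^2-1}\int(\vartheta-1)\big(a_d(u)^2-1\big)\dd\mu .
\]
Let $P(u)=1/\cosh\pi u$, a probability density. We introduce a Markov operator and a weight on $\{2,3,\dots\}\times\mathbb R$:
\[
(T\beta)_d=P*\Big(\frac{d+2}{2d}\,\beta_{d+1}+\frac{d-2}{2d}\,\beta_{d-1}\Big),\qquad
\mathsf w(d,u)=\Big(1+\frac{u^2}{d^2}\Big)^2=\frac{\ell}{d^2}.
\]

\begin{lemma}\label{linear}
We have $\beta=T\beta+\varepsilon$, where $|\varepsilon_d(u)|+|\varepsilon_d'(u)|\prec\mathsf w(d,u)$ for $d\le N$.
\end{lemma}
\begin{proof}
Consider $\mathcal G(u,y)=\int(\vartheta-1)(c_d(z)-1)\dd\mu$. It is a linear combination of values of $\psi$ on words which contain the pair once and $O(N)$ real lines. So it is even in $y$, and rational of degree $m\lesssim N^2$ in $u$ and in $y$. In either variable its poles stay at distance at least $1/2$ from the strip $|y|\le1/2$.

By the Cauchy--Schwarz inequality, $|\mathcal G|\le N^C$ on the strip. On an interval of length $1/m$ the denominator varies by a bounded factor. Markov's inequality for the numerator then gives $|\Delta\mathcal G|\le N^{C'}$ on the closed strip.

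Inside the strip we use \eqref{harm}. Since $|c_d|=1$, we have $|\bar\partial c_d|=|\partial c_d|$, and hence
\[
|\Delta\mathcal G|\le8\|\partial c_d\|_\mu^2\prec\ell\,\delta^{-2}\qquad\text{for }\delta\ge N^{-C'}.
\]

On the central line $\mathcal G(u,0)=(d^2-1)\beta_d(u)$. On the boundary, Lemma \ref{fusion} splits the trace \eqref{psi} into two parts, with weights $d^{-2}$ and $1-d^{-2}$. The first part does not contribute to $\mathcal G$, so
\[
\mathcal G(u,\pm\tfrac12)=(1-d^{-2})\int(\vartheta-1)\big(a_{d+1}(u)a_{d-1}(u)-1\big)\dd\mu .
\]
Here we substitute $2a_{d+1}a_{d-1}=a_{d+1}^2+a_{d-1}^2-(a_{d+1}-a_{d-1})^2$. The last term contributes $\prec\ell$ by Proposition \ref{sumrules}.

Green's formula in the strip reads
\[
\mathcal G(\cdot,0)=P*\mathcal G(\cdot,\tfrac12)-\int_{-1/2}^{1/2}G_y*\Delta\mathcal G(\cdot,y)\dd y,\qquad
G_y(u)=\frac1{4\pi}\log\frac{\cosh\pi u+\cos\pi y}{\cosh\pi u-\cos\pi y}.
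\]
We have $\int(1+u^4)(|G_y|+|G_y'|)\dd u\lesssim\delta\,(1+|\log|y||)$. The two bounds on $\Delta\mathcal G$ therefore show that the integral term and its derivative are $\prec\ell$. It remains to divide by $d^2-1$.
\end{proof}

\subsection{Solution of the linear equation}

\begin{proposition}\label{solution}
For $1\le n\le N$, $d\le N$ and $|u|\lesssim d$,
\begin{align}
\beta_2'(0)&\prec n^{-1/2}\|\vartheta-1\|_\mu+n^{1/2},\label{A}\\
\beta_d(u)-\beta_2(0)-u\beta_2'(0)&\prec d^2,\label{B}\\
\beta_d'(0)-\beta_2'(0)&\prec1\qquad\text{for fixed }d.\label{C}
\end{align}
These bounds remain true if $\vartheta$ is multiplied by $e^{i(xk+t\omega)}$ with real $|x|,|t|\le N$. For fixed $d$ it may also be multiplied by $e^{it\omega_d}$.
\end{proposition}
\begin{proof}
To remove the periodicity of $T$ we use $\mathbb T=(T+T^2)/2$. Then
\begin{equation}\label{iter}
\beta=\mathbb T^n\beta+\sum_{j<n}\mathbb T^j\tilde\varepsilon,\qquad\tilde\varepsilon=\varepsilon+T\varepsilon/2 ,
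\end{equation}
and $\tilde\varepsilon$ obeys the same bounds as $\varepsilon$. By Proposition \ref{sumrules}, $\beta\lesssim\|\vartheta-1\|_\mu\,\mathsf w$.

Let $\varphi_d(\theta)=C^{(2)}_{d-2}(\cos\theta)/C^{(2)}_{d-2}(1)$ be the normalized Gegenbauer polynomials. They satisfy $|\varphi_d|\le1$ and $1-\varphi_d\lesssim d^2\theta^2$. By their recurrence relation, $\varphi_d(\theta)e^{ipu}$ is an eigenfunction of $T$ with eigenvalue $\zeta=\cos\theta/\cosh(p/2)$. By orthogonality, the kernel of $\mathbb T^j$ from $(d,u)$ to $(d',u')$ is, for $j\ge1$, a constant multiple of
\[
d'^2(d'^2-1)\int_0^\pi\!\!\int_{\mathbb R}\Big(\frac{\zeta+\zeta^2}2\Big)^j\varphi_d\,\varphi_{d'}\,e^{ip(u-u')}\sin^4\theta\dd p\dd\theta .
\]
Moreover $|\zeta+\zeta^2|/2\le\exp(-c\theta^2-c\min(p^2,|p|))$ for some $c>0$. The kernel is therefore $O(d'^4j^{-3})$.

Applying the linear functionals on the left of \eqref{A}, \eqref{B} and \eqref{C} replaces $\varphi_de^{ipu}$ by
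\[
ip,\qquad \varphi_de^{ipu}-1-ipu,\qquad ip\,(\varphi_d-1).
\]
This multiplies the bound on the kernel by $j^{-1/2}$, $d^2j^{-1}$ and $d^2j^{-3/2}$ respectively.

Let $(d_j,u_j)$ be the walk generated by $\mathbb T$, started at $(d,u)$. For every integer $l\ge1$ its moments satisfy $\mathbb E(d_j+|u_j|)^{2l}\lesssim(d^2+j)^l$. Indeed $Td^{2l}\le d^{2l}+C_ld^{2l-2}$, and the steps of $u_j$ are symmetric with exponential tails. Also $|P'|\le\pi P$. So, for $d^2\le j\le N^C$, the region outside the box $d',|u'|\le N^\epsilon\sqrt j$ contributes less than any power of $1/N$. The integral of $d'^4\,\mathsf w$ over this box is $O(N^{6\epsilon}j^3)$. Hence, if $|F|\le\mathsf w$, the three functionals of $\mathbb T^jF$ are
\[
\prec j^{-1/2},\qquad\prec d^2j^{-1},\qquad\prec d^2j^{-3/2}.
\]
The first of these bounds, and the bound $(\mathbb T^jF)_2(0)\prec1$, hold for all $j\ge1$. Together with \eqref{iter} this proves \eqref{A}.

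For \eqref{B} and \eqref{C} we take $n$ equal to a large power of $N$. The first term of \eqref{iter} is then negligible, because $\|\vartheta-1\|_\mu\le N^C$. The terms with $j\ge d^2$ have the required sum. For \eqref{C} there are finitely many other terms.

For \eqref{B}, the terms with $j<d^2$ evaluated at $(2,0)$ contribute $\prec d^2$. To bound those evaluated at $(d,u)$, note that $F(d)=1/(d^2-1)$ satisfies $F-\mathbb TF\ge F-TF\ge d^{-4}$. Thus $\sum_j\mathbb E\,d_j^{-4}\le F(d)$, and
\[
\sum_{j<d^2}\mathbb E\,\mathsf w(d_j,u_j)\prec d^2+d^4F(d)\lesssim d^2 .
\]

Finally, by \eqref{trotter} and $\|k\|_\mu\lesssim1$, each of the more general functions $\vartheta$ is at distance $O(1)$ in $L^2(\mu)$ from a test function, with $N$ replaced by a power of $N$. By the Cauchy--Schwarz inequality, this changes the three left-hand sides by $\prec1$, $\prec d$ and $\prec1$.
\end{proof}

\subsection{Proof of Theorem \ref{reduction}}

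\emph{Upper bounds in I).} Let $\sigma(t)=\|e^{it\omega}-1\|_\mu$, so that $(\sigma^2)'=2\int\omega\sin t\omega\dd\mu$. We have
\[
\beta_2'(0)=\frac{2i}3\int(\vartheta-1)\,\omega e^{2ik}\dd\mu .
\]
Apply \eqref{A} with $\vartheta=e^{it\omega-2ik}$. Since $\int|\omega k|\dd\mu\prec1$, we get $(\sigma^2)'\prec n^{-1/2}\sigma+n^{1/2}$. Integrating up to time $t$ with $n\asymp t^{2/3}$ gives $\sigma(t)^2\prec t^{4/3}$. The upper bound for $\nu$ follows from \eqref{munu} with $M\asymp t^{2/3}$.

We record a consequence. For real $x$,
\[
\min(x^2,|x|)\lesssim\sum_{j\ge0}2^j\int_0^1|e^{i2^{-j}xv}-1|^2\dd v .
\]
Using also $\sigma(t)\le t\|\omega\|_\mu$ for small times, we obtain
\begin{equation}\label{min}
\int\min\big(t^2\omega^2,|t\omega|\big)\dd\mu\prec1+|t|^{4/3}.
\end{equation}

\emph{Lower bound in I).} For $V=(d,u)$ and $W=(2,v)$, spin conservation and \eqref{rline} give
\[
\big(b(V),b(W)\big)=\frac{d^2-1}{12\,((u-v)^2+d^2/4)} .
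\]
By \eqref{corr}, inserting $U_e^x$ multiplies this by $r_d(u)^x$ if $x\ge0$, and by $r_2(v)^{|x|}=O(v^2)$ if $x<0$. We differentiate at $v=0$ and take $u=d$, $M=d^2$. The result is
\[
\int(\bar a_d(d)-1)\,i\omega e^{ik}\dd\mu\asymp d .
\]
Multiply by $t$ and replace $it\omega$ by $e^{it\omega}-1$. By \eqref{min} the error is $\prec t^{4/3}$, which is negligible if $d\asymp t^{1/3+\epsilon}$ and $N=t^2$. Thus
\[
td\lesssim\|a_d(d)-1\|_\mu\,\|e^{it\omega}-1\|_\mu\lesssim d^3\|e^{it\omega}-1\|_\nu .
\]
This gives $\|e^{it\omega}-1\|^2_\nu\ge C^{-1}t^{2/3-4\epsilon}$.

\emph{Proof of II).} Put $a=a_d(u)$, $\phi=2q_d(k+u\omega)$ and $E=a^2e^{-i\phi}$. By Proposition \ref{sumrules} and part I), both $\|a^2-1\|_\mu^2$ and $\|e^{i\phi}-1\|^2_\mu$ are $\prec d^4$. Estimate \eqref{B} says that
\[
\int(\vartheta-1)\big[a^2-1-q_d(e^{2ik}-1)-2iq_du\,\omega e^{2ik}\big]\dd\mu\prec d^4 .
\]
The bracket differs from $a^2-e^{i\phi}$ by
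\[
O\big(\min(\phi^2,|\phi|)+d^2k^2+d^3|\omega k|\big).
\]
The integral of this error is $\prec d^4$, by \eqref{min}. Hence $\int(\vartheta-1)(a^2-e^{i\phi})\dd\mu\prec d^4$.

We use this with $\vartheta=E^je^{-i\phi}$ and the identities
\begin{align*}
|E^{j+1}-1|^2-|E^j-1|^2&=|E-1|^2-2\operatorname{Re}\,(E^j-1)(E-1),\\
(E^j-1)(E-1)&=(\vartheta-1)(a^2-e^{i\phi})+(1-e^{-i\phi})(a^2-e^{i\phi}).
\end{align*}
Summing over $j$ gives $\|E^n-1\|_\mu^2\prec nd^4$ for $n\ge1$. Now \eqref{munu} with $M\asymp d^2\sqrt n$ proves II) for even exponents. For odd exponents we add $\|a-e^{i\phi/2}\|_\nu^2\prec d^2$, which follows from I) and the triangle inequality.

\emph{Proof of III).} Let $\Omega=\omega_d-q_d\omega$. We have $\int|\omega_d|\,|a_d(0)^2-1|\dd\mu\prec1$, and the same for $d=2$. So \eqref{C} gives $\int(\vartheta-1)\Omega\dd\mu\prec1$. With $\vartheta=e^{it\Omega}$, this shows that the time derivative of $\|e^{it\Omega}-1\|_\mu^2$ is $\prec1$. We conclude by \eqref{munu} with $M\asymp\sqrt t$. \qed

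\section{Classical limit}

Take $n$ classical lines of rapidity $\tau$ followed by $m$ lines of rapidity $0$, carrying independent uniform spins $\xi_1,\dots,\xi_{n+m}$. Move the last $m$ lines to the front using $nm$ gates $r$, and let $f$ be the $z$-component of their final total spin. We put
\[
\psi_\cl(n,m)=\mathbb E\,\big(\xi_1^z+\dots+\xi_n^z-f\big)^2 .
\]
The gates preserve the product measure. As in \eqref{circuit}, the model (C) therefore satisfies, for $|x|<2n$,
\begin{equation}\label{circuitcl}
\Var(x,2\tau n)=\psi_\cl(n-\tfrac x2,n+\tfrac x2).
\end{equation}

\begin{theorem}\label{classical}
Fix $\tau>0$, and let $d=2s+1$ and $u_d=\tau(s+1)$. Then
\[
\frac{\psi\big(n[d,u_d]-m[d,0]\big)^{1/2}}{s+1}=\psi_\cl(n,m)^{1/2}+O\big((n+m)^4d^{-1/6}\big).
\]
\end{theorem}

What matters is that the error is polynomial in $n+m$. The reason is the following lemma, which rests on the description of $r$ by matrix refactorization \cite{Ves,KP}.

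\begin{lemma}\label{degree}
At any intermediate stage of the exchange, regard $f$ as a function of one of the current spins, the others being fixed. Then $\int_{S^2}|\nabla f|\lesssim m^2$.
\end{lemma}
\begin{proof}
The gate satisfies
\begin{equation}\label{lax}
(\lambda+\tau+i\xi_1\cdot\boldsymbol\sigma)(\lambda+i\xi_2\cdot\boldsymbol\sigma)
=(\lambda+i\xi_1'\cdot\boldsymbol\sigma)(\lambda+\tau+i\xi_2'\cdot\boldsymbol\sigma).
\end{equation}
Hence the ordered product $\mathcal M(\lambda)$ of these factors over all lines is the same at every stage. At the last stage $\mathcal M=\mathcal M_0\mathcal M_\tau$. Here $\mathcal M_0$ is monic of degree $m$, with determinant $\Pi=(\lambda^2+1)^m$, and $\det\mathcal M_\tau$ is coprime to $\Pi$. The number $f$ is a linear function of the subleading coefficient of $\mathcal M_0$.

The adjugate $K=\operatorname{adj}\mathcal M_0$ is monic of degree $m$ and solves $K\mathcal M\equiv0\bmod\Pi$. This linear system for the $4m$ lower coefficients of $K$ is injective. Indeed, $K'\mathcal M\equiv0$ implies $K'\mathcal M_0=\Pi Q$ for a matrix polynomial $Q$. Then $K'=QK$, and $\deg K'<m$ forces $Q=0$.

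The coefficients of the system are affine in the chosen spin. By Cramer's rule for the normal equations, $f$ is a ratio of polynomials of degree at most $8m$ in this spin. On any circle of the sphere it is thus constant or takes each value at most $16m$ times. Since $|f|\le m$, its variation on each circle is at most $32m^2$. We integrate over the circles around three orthogonal axes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}]
We use spin coherent states \cite{Lieb}. Let $\Op(F)=d\int F(\xi)|\xi\rangle\langle\xi|\dd\xi$, with the uniform probability measure $\mathrm d\xi$, and similarly for several spins. Then $\|\Op(F)\|\le\|F\|_2$ and $\Op(\xi)=\bS/(s+1)$.

Put $\cR=\cR(u_d)$. Let $(\xi,\eta)$ be two configurations of two spins, with joint density $d^2|\langle\eta|\cR|\xi\rangle|^2$. Both marginals are uniform. For real functions $F$ and $\tilde F$,
\begin{equation}\label{coupling}
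\big\langle\Op(\tilde F)\,\cR^{-1}\Op(F)\cR\big\rangle=\mathbb E\,\tilde F(\xi)F(\eta).
\end{equation}
It follows that
\begin{equation}\label{step}
\big\|\cR^{-1}\Op(F)\cR-\Op(F\circ r)\big\|^2\le\mathbb E\,|F(\eta)-F(r(\xi))|^2 .
\end{equation}
This remains true if $F$ depends on further spins, since their quantization is a contraction.

We claim that $\eta$ is close to $r(\xi)$. The Yang--Baxter equation with a spin-1/2 line is the quantum version of \eqref{lax}. It says that $\cR^{-1}\Op(F)\cR=\Op(\tilde F)$ exactly, for the components of
\[
F=\tilde F=\xi_1+\xi_2\qquad\text{and of}\qquad F=\tau\xi_1-\xi_1\times\xi_2,\quad\tilde F=\tau\xi_2-\xi_1\times\xi_2 .
\]
For these polynomials $\|\Op(F)\|^2=\|F\|_2^2+O(1/d)$, and likewise for $\tilde F$. So \eqref{coupling} gives $\mathbb E|F(\eta)-\tilde F(\xi)|^2\lesssim1/d$. The point $r(\xi)$ solves the equations $F(\eta)=\tilde F(\xi)$. The linear map $\eta_1\mapsto\tau\eta_1-\eta_1\times\Sigma$ has an inverse of norm at most $1/\tau$. Hence
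\[
\mathbb E|\eta-r(\xi)|^2\lesssim1/d .
\]

Now let $A$ and $B$ be any two uniform points of $S^2$, or of $S^2\times S^2$, with $\mathbb E|A-B|^2\lesssim1/d$. On the event $|A-B|\le\epsilon$, compare both $f(A)$ and $f(B)$ with the values of $f$ on the ball of radius $\epsilon$ around $A$. This ball lies in the ball of radius $2\epsilon$ around $B$. So this event contributes $O(\epsilon\int|\nabla f|)$ to $\mathbb E|f(A)-f(B)|$. By Lemma \ref{degree} and $|f|\le m$,
\begin{equation}\label{holder}
\mathbb E|f(A)-f(B)|^2\lesssim\epsilon m^3+\frac{m^2}{d\epsilon^2}\lesssim m^3d^{-1/3}\qquad(\epsilon=d^{-1/3}).
\end{equation}

We apply \eqref{step} and \eqref{holder} to the $nm$ gates in turn. The errors add, since the gates are unitary. With $F=\xi_1^z+\dots+\xi_n^z-f$, we obtain
\[
\big\|(s+1)^{-1}\big(S_V-\cR_{VW}^{-1}S_W\cR_{VW}\big)-\Op(F)\big\|\lesssim nm^{5/2}d^{-1/6}.
\]
Finally $\|F\|_2^2-\|\Op(F)\|^2=\frac12\mathbb E|F(\xi)-F(\eta)|^2$, where now each $\eta_j$ is drawn independently with density $d|\langle\eta_j|\xi_j\rangle|^2$. Changing one spin at a time and using \eqref{holder}, we bound this by $C(n+m)^5d^{-1/3}$.
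\end{proof}

\section{Scaling limit and universality}

We can now state the main result.

\begin{theorem}\label{main}
There exist $c>0$ and a continuous even function $g:\mathbb R\to[0,\infty)$, with $g(0)>0$ and $g(y)\sim|y|$ at infinity, with the following property. For each of the models (H), (F) and (C), for every spin $s$ and every $\tau>0$,
\[
\Var(x,t)=(\chi t)^{2/3}\,g\Big(\frac{\chi x}{(\chi t)^{2/3}}\Big)+O(t^{2/3-c})\qquad(t\to\infty),
\]
uniformly for $|x|\le t^{2/3+c}$. Only the implied constant depends on the model.
\end{theorem}

\begin{proof}
For real $x$ and $t$ put
\[
\mathcal N(x,t)=\|e^{i(xk+t\omega)}-1\|_\nu,\qquad F_t(y)=t^{-1/3}\mathcal N(yt^{2/3},t).
\]
The function $\mathcal N$ is subadditive. It satisfies $\mathcal N(x,0)\lesssim|x|^{1/2}$, and $\mathcal N(0,t)\prec1+|t|^{1/3}$ by Theorem \ref{reduction}. Below, $N$ is a fixed power of $t$. Fix $\tau>0$ and define the classical quantity
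\[
W_n(y)=\tfrac12(\tau n/6)^{-1/3}\psi_\cl(n,m)^{1/2},\qquad m=n-\big\lfloor3y(\tau n/6)^{2/3}\big\rfloor .
\]

\emph{Comparison with the classical circuit.} We claim that, with $c_1=1/2500$,
\begin{equation}\label{compare}
F_t(y)-W_n(y)\lesssim t^{-c_1}\qquad\text{for }\ t^{1/200}\le n\le2t^{1/100},\quad|y|\le t^{1/800}.
\end{equation}
For large $t$ we have $n/2\le m\le2n$. Choose the largest $d$ such that
\[
t_*=nq_du_d=\tau n(d^2-1)(d+1)/6\le t,
\]
and put $x_*=q_d(n-m)$. Then
\[
d\asymp(t/n)^{1/3},\qquad t-t_*\lesssim t/d,\qquad x_*-yt^{2/3}\lesssim d^2+|y|t^{2/3}/d .
\]
By subadditivity,
\[
F_t(y)-t^{-1/3}\mathcal N(x_*,t_*)\prec n^{-1/3}+d^{-1/3}+(|y|/d)^{1/2}.
\]
Part II) of Theorem \ref{reduction}, applied to the lines $(d,u_d)$ and $(d,0)$, gives
\[
\mathcal N(x_*,t_*)-\psi\big(n[d,u_d]-m[d,0]\big)^{1/2}\prec d\,n^{1/4}\asymp t^{1/3}n^{-1/12}.
\]
Theorem \ref{classical} shows that $t^{-1/3}\psi(\cdots)^{1/2}=W_n(y)+O(n^4d^{-1/6})$. The largest of these errors is $\prec n^{-1/12}\le t^{-1/2400}$, which proves \eqref{compare}.

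\emph{Convergence.} If $t\le t'\le t^2$, the integer $n=\lceil t^{1/100}\rceil$ is allowed in \eqref{compare} for both $t$ and $t'$. So $F_t-F_{t'}\lesssim t^{-c_1}$. Summing along $t,t^2,t^4,\dots$, we find a limit $F$ with
\begin{equation}\label{limit}
F_t(y)=F(y)+O(t^{-c_1}),\qquad|y|\le t^{1/800}.
\end{equation}
It does not depend on $\tau$, because $F_t$ does not. By \eqref{compare}, $W_n$ converges to $F$ at a power-law rate as well.

By subadditivity, $F$ is H\"older continuous with exponent $1/2$, and $\big|F(y)-\frac12|y|^{1/2}\big|\le F(0)$. It is even by \eqref{ham} and the reflection symmetry of the Heisenberg chain. If $F(0)$ were zero, \eqref{limit} would contradict the lower bound in part I) of Theorem \ref{reduction}. We put
\[
g(y)=2^{2/3}F(2^{4/3}y)^2 .
\]

\emph{The three models.} For (H) and (F) we have $q_d=4\chi$. By \eqref{ham}, \eqref{circuit} and parts II) and III) of Theorem \ref{reduction},
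\[
\Var(x,t)^{1/2}-\mathcal N(4\chi x,-2\chi t)\prec t^{1/4}.
\]
For (F) we have dropped a time shift of order $x$, which costs $\prec|x|^{1/3}$. Since $\mathcal N(x,-t)=\mathcal N(-x,t)$, the result follows from \eqref{limit} if $c$ is small enough.

For (C), formula \eqref{circuitcl} and the convergence of $W_n$ give
\[
\Var(x,2\tau n)=4(\tau n/6)^{2/3}F\Big(\frac{x}{3(\tau n/6)^{2/3}}\Big)^2+O(n^{2/3-c}).
\]
This is the stated formula with $\chi=1/3$ and $t=2\tau n$.
\end{proof}

The theorem gives the scaling collapse of the dynamical correlation function.

\begin{corollary}
For the chains (H), the variance of the spin transferred across a bond is asymptotic to $g(0)(\chi t)^{2/3}$. With $L_t=(\chi t)^{2/3}/\chi$, for every $\varphi\in C_c^\infty(\mathbb R)$,
\[
\lim_{t\to\infty}\frac1\chi\sum_x\varphi(x/L_t)\,\langle S^z_x(t)S^z_0\rangle=\frac12\int g(y)\varphi''(y)\dd y .
\]
The limiting profile $g''/2$ does not depend on $s$ and is not the Dirac mass.
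\end{corollary}
\begin{proof}
The limit follows from \eqref{second} by summation by parts. If $g''/2$ were the Dirac mass, $g(y)-|y|$ would be the positive constant $g(0)$. For $s=1/2$, formula \eqref{ham} and reflection symmetry give
\[
\Var(x,t)-|x|/4=\int\cos(kx)\,|e^{it\omega/2}-1|^2\dd\nu .
\]
By part I) of Theorem \ref{reduction}, the Fej\'er sum of the left side over $|x|<M$ is $\prec t^{4/3}$. For $M\asymp t^{2/3+c/2}$, Theorem \ref{main} would make it of order $t^{4/3+c/2}$, a contradiction.
\end{proof}

\section*{Conclusion and outlook}

We have shown that spin transport in the integrable isotropic chains at infinite temperature is governed by one scaling function. The spin and the discretization of time enter only through explicit scale factors. Quantum effects disappear in the limit, so that $g$ can be computed from the classical circuit.

We have not obtained $g$ in closed form, and we do not decide whether it is a rescaling of the Pr\"ahofer--Spohn function. By Theorem \ref{main}, this question has the same answer for all the models considered here, and it can be studied on the classical one. The higher cumulants, finite temperatures and the behavior near a boundary with a non-diagonal field are not covered by our results.

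\appendix
\section{Spectral gap on vector operators}

We prove Lemma \ref{gap}. Let $\bS=\bS_1+\bS_2$ be the total spin of the pair, and $\lambda=u+i/2$. The $R$-matrix of the pair with the line $e$ is unitary by Lemma \ref{unitary}. It has the form
\[
\mathcal L=Z^{-1}\big(\mathrm{const}-\tfrac12\bS^2+i\boldsymbol\sigma\cdot(\lambda\bS+\bY)\big),\qquad
\bY=-iy(\bS_1-\bS_2)-\bS_1\times\bS_2 ,
\]
with $|Z|\lesssim d^2+u^2$. We have $2\operatorname{Re}\langle X^*(1-\Phi_V)X\rangle=\|[\mathcal L,X]\|^2=|Z|^{-2}Q(X)$, where
\[
Q(X)=\big\|[\tfrac12\bS^2,X]\big\|^2+\sum_{j=x,y,z}\big\|[\lambda S^j+Y^j,X]\big\|^2 .
\]
It is enough to prove $d^2\|X\|^2\lesssim Q(X)$ for self-adjoint $X$.

The operator $\mathbf T=(\bS_1-\bS_2)/2$ changes $J$ by $\pm1$, and in the standard scalar product
\begin{equation}\label{T}
\langle J,m|T^z|J-1,m\rangle^2=\frac{(d^2-J^2)(J^2-m^2)}{4(4J^2-1)},\qquad1\le J\le d-1 .
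\end{equation}
Moreover $\bY=-2iy\mathbf T+i[\frac12\bS^2,\mathbf T]$. In a basis orthonormal for $\Gamma$, with suitable phases, $Y^z$ is therefore real symmetric, with
\[
Y^z_{J,J-1}=y_J\sqrt{J^2-m^2},\qquad y_J^2=\frac{(J^2-4y^2)(d^2-J^2)}{4(4J^2-1)} .
\]
Thus $y_J^2\asymp d^2-J^2$ for $J\ge2$, and $y_1\lesssim d$. By the Wigner--Eckart theorem, $X_{JJ}=a_Jm$ and $X_{J,J-1}=b_J\sqrt{J^2-m^2}$ for some numbers $a_J$, $b_J$. Hence
\[
d^2\|X\|^2\asymp\sum_{J\ge1}J^3\big(a_J^2+|b_J|^2\big).
\]
We keep in $Q$ the first term and the entries $(J,J-1)$ and $(J+1,J-1)$ of $[Y^z,X]$. This gives
\begin{equation}\label{three}
\sum_{J\ge1}J^5|b_J|^2+\sum_{J\ge2}J^5(d^2-J^2)(a_J-a_{J-1})^2+\sum_{J=1}^{d-2}J^5|y_{J+1}b_J-y_Jb_{J+1}|^2\lesssim d^2Q(X).
\end{equation}
We shall use Hardy's inequality: for $1\le J_0\le K$,
\[
\sum_{J=J_0}^KJ^3|f_J|^2\lesssim K^4|f_K|^2+\sum_{J=J_0}^{K-1}J^5|f_{J+1}-f_J|^2 .
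\]

We first show that $\sum J^3|b_J|^2\lesssim Q(X)$. The first sum in \eqref{three} controls the terms with $J\ge d/4$, and all terms if $d\le8$. For the remaining $J\ge2$, apply Hardy's inequality to $f_J=b_J/y_J$, average over $d/4\le K\le d/2$, and use the third sum. For $J=1$ use $y_2|b_1|\le|y_2b_1-y_1b_2|+y_1|b_2|$.

Next let $K=\lceil d/2\rceil$ and $a=a_K$. For $J\le K$ we apply Hardy's inequality to $a_J-a$. For $J>K$ the Cauchy--Schwarz inequality gives
\[
\sum_{J>K}(a_J-a)^2\le d\sum_{J>K}(d-J)(a_J-a_{J-1})^2 .
\]
By the second sum in \eqref{three}, $\sum J^3(a_J-a)^2\lesssim Q(X)$. We have thus shown that
\[
X=aS^z+X',\qquad d\,\|X'\|\lesssim Q(X)^{1/2}.
\]

It remains to bound $a$. We have
\[
Q(S^z)=2\big(|\lambda|^2\|S^z\|^2+\|Y^z\|^2\big)\asymp(|\lambda|^2+d^2)\,d^2 ,
\]
where for $d=2$ we use $|\lambda|\ge1/2$. The sesquilinear form of $Q$ satisfies $Q(S^z,X)=\langle B^*X\rangle$, with
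\[
B=\sum_j\big[\bar\lambda S^j+Y^j,[\lambda S^j+Y^j,S^z]\big].
\]
The commutator $[Y^x,Y^y]$ is a polynomial of degree three in the spins. It is a component of a vector operator and changes $J$ by an even number, so it commutes with $\bS^2$. Its norm is then independent of the metric and is $O(d^3)$. Therefore $\|B\|\lesssim(|\lambda|^2+d^2)\,d$. Finally,
\[
|a|\,Q(S^z)\le Q(S^z)^{1/2}Q(X)^{1/2}+\|B\|\,\|X'\| .
\]
This gives $|a|\,d^2\lesssim Q(X)^{1/2}$, and hence $d\,\|X\|\lesssim Q(X)^{1/2}$. \qed

\end{document}
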